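\documentclass[reqno,oneside]{amsart}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\usepackage[textwidth=16cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\leps}{|\log\eps|}
\newcommand{\dd}{\mathrm d}
\newcommand{\jj}{\mathrm j}
\newcommand{\MM}{\mathbf M}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\JJ}{\mathcal J}
\newcommand{\DD}{\mathcal D}
\newcommand{\asm}{\mathcal{AS}^{(m)}}
\newcommand{\lsm}{\mathcal{LS}^{(m)}}
\newcommand{\ren}{\mathcal W^{(m)}}
\newcommand{\drr}{\,\frac{\dd r}{r}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
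\newtheorem{remark}{Remark}

\begin{document}

\title[Renormalized energy in arbitrary dimension]{Renormalized energy of integer and fractional vortices on Riemannian manifolds of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sum of a Ginzburg--Landau energy and of the area of the jump set for sections of a Hermitian line bundle over a closed Riemannian manifold of dimension $n\ge3$. Low-energy states have vortices of codimension two and degree $1/m$, which for $m\geq2$ bound walls of codimension one. We subtract the logarithmic part of the minimal energy and prove a compactness and $\Gamma$-convergence theorem for the remainder. No uniqueness, nondegeneracy or regularity of the limiting area-minimizing currents is assumed. For $m=1$ this extends the renormalized energy of Bethuel, Brezis and H\'elein to all dimensions. On K\"ahler manifolds we compute the limit energy and show that, for $m=1$ and base point free linear systems, the divisors it selects are smooth outside a set of real codimension eight.
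\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ordered media often contain defects of different dimensions that are attached to one another. In a crystal a partial dislocation bounds a stacking fault. In a nematic liquid crystal a half-integer disclination bounds a surface across which any orientation of the director has to jump. The shape of such a pattern results from the competition between the tension of the defects and their long-range interaction. In two dimensions, where vortices are points, variational coarse graining describes this competition very precisely. The aim of this paper is to reach the same precision when vortices are curves or submanifolds of higher dimension.

The two-dimensional theory starts with the renormalized energy of Bethuel, Brezis and H\'elein \cite{BBH}. It was recast as a $\Gamma$-limit in \cite{AP} and extended to surfaces in \cite{IJ}. Fractional vortices joined by strings were treated in \cite{BCDP,GMM} in the plane, and by Badal and Cicalese \cite{BC} on closed surfaces. In dimension $n\ge3$ the term of order $\leps$ is well understood: it is the area of the vortex set, see \cite{Riv,LR,JS,ABO}, \cite{CDO} for line bundles, and \cite{CFW} for other targets. Much less is known at order one. In three dimensions there are lower bounds with errors of order $\log\leps$ \cite{Rom}, and fine expansions for filaments clustering along one smooth nondegenerate curve \cite{CJ,RSS}. In any dimension Badran \cite{Bad} has computed a renormalized energy for circle-valued maps with a \emph{prescribed} singular set of class $C^{1,1}$. However, the vortex set of a Ginzburg--Landau minimizer is free, and its limit may be singular or one of a continuum of area minimizers. In this generality we are not aware of an earlier proof even of the fact that the term of order one is bounded from below.

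Let $M$ be a closed, connected, oriented Riemannian manifold of dimension $n\ge3$, and let $L\to M$ be a Hermitian line bundle with a metric connection. Given an integer $m\ge1$, let $\asm$ be the set of sections $u\in SBV^2(L)$ whose traces satisfy $(u^+)^{\otimes m}=(u^-)^{\otimes m}$ on the jump set $\JJ_u$. We consider
\begin{equation}\label{GL}
GL_\eps(u):=\int_M\frac12|\nabla u|^2+\frac1{4\eps^2}(1-|u|^2)^2\;+\;\HH^{n-1}(\JJ_u),\qquad u\in\asm .
\end{equation}
For the tangent bundle of a surface this is the functional of \cite{BC}. For $m=1$ there are no jumps and \eqref{GL} is the usual Ginzburg--Landau energy.

The vortices of $u$ form an integral $(n-2)$-cycle in the class Poincar\'e dual to $m\,c_1(L)$, and they cost $\frac{\pi}{m^2}\leps$ per unit area. Let $A_*$ be the least mass in this class. Our main result, Theorem \ref{thm:main}, states that
\begin{equation}\label{intro}
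GL_\eps-\frac{\pi}{m^2}A_*\leps\quad\xrightarrow{\ \Gamma\ }\quad \ren(u)+\HH^{n-1}(\JJ_u)+\gamma_mA_* .
\end{equation}
Here $u$ ranges over the unit sections whose vortex cycle is area-minimizing, $\ren(u)$ is the finite part of the Dirichlet energy of $u$, and $\gamma_m$ is the planar core energy. Sequences along which the left-hand side of \eqref{intro} is bounded are compact. Their gradients are bounded in $L^{2,\infty}$, as in the planar estimates of \cite{ST}, and their limit vortex cycle has multiplicity one.

Formula \eqref{intro} is a selection principle among area minimizers. It has most content on a K\"ahler manifold, where all effective divisors in a class have the same area, just as all configurations of a given number of points do on a surface. In the self-dual abelian Higgs model all these divisors are equally good \cite{Bra}. For \eqref{GL} they are not. In Theorem \ref{thm:kahler} we show that the divisor $Y=\{s=0\}$ has the renormalized energy
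\[
\frac12\int_M\tau\log|s|-\pi\int_Y\log|\nabla s| ,
\]
where $\tau$ is the trace of the curvature. (Related integrals occur in the K-energy of hypersurfaces \cite{PS}.) Its minimizers are more regular than general area minimizers, which may be singular in codimension four of $M$: in the absence of base points their singular set has real codimension at least eight. For instance, Ginzburg--Landau minimizers in $\mathcal O(d)$ over $\C\mathbb P^2$ or $\C\mathbb P^3$ concentrate on smooth hypersurfaces.

Let us describe the main obstacles. The planar theory rests on the ball construction \cite{Jer,San}. In higher dimension one usually applies it on two-dimensional slices. This loses $\leps$ times the tilt of the vortex set, which is far too much. We decompose instead the Dirichlet energy of the phase as $\pi\int Q_r\drr$, where $Q_r$ is a nonnegative quadratic form of the vorticity at scale $r$ that equals the area on a plane. A decomposition into scales was used in \cite{CGM} to find the leading term of a dislocation energy. Here we need $Q_r\ge A_*$ up to errors that are \emph{summable} over $\leps$ scales. For an almost minimal cycle we show that the error at scale $r$ is controlled by the increment of a bounded, almost monotone function of the density ratios (Proposition \ref{prop:one}). This estimate uses no information on the singular set.

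The second difficulty is that the vortex cycle of $u$ is not almost minimal. At the scale $r=e^t\eps$ we replace it by the cycle that realizes its flat norm with length parameter $\rho$, a regularization familiar from \cite{MV}. The choice of $\rho$ is the delicate point, and we take $\rho\approx t^{3/4}r$. The lack of minimality then costs $(r/\rho)^2\approx t^{-3/2}$, which is summable. The replacement costs $t^{3/4}$ times the mass removed at that stage. This is affordable, because that mass has already contributed to the energy at all the $t$ previous scales.

Finally, we have to recover the exact core energy without knowing that the vortex set is flat at scale $\eps$. We do so by slicing only the high-frequency part of the energy. This part is bounded, and it dominates the high-frequency energy of the slices.

\section{Preliminaries}

We set $k:=n-2$ and embed $M$ isometrically in some $\R^N$. The notations $|x-y|$ and $B_r(x)$ refer to $\R^N$, while $\dist$ is the geodesic distance. We write $D_r$ for a planar disc centered at the origin, $x=(x',x'')\in\R^k\times\R^2$, and $\alpha_0:=\dd\arg x$ on $\R^2$. Currents of dimension $k$ are identified with distributional $2$-forms. For an integral current $S$ we denote by $\MM(S)$, $\|S\|$ and $\vec S$ its mass, mass measure and orientation. Our references are \cite{Sim} for currents and \cite{AFP}, \cite[Appendix A]{BC} for $SBV$. Constants $C$ may change from line to line and never depend on $\eps\in(0,1)$.

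\subsection{Vorticity}

Let $E:=L^{\otimes m}$, with the induced connection. For a section $v$ we set $\jj(v):=\langle\nabla v,iv\rangle$ and $\alpha(v):=\jj(v)/|v|$, with $\alpha(v)=0$ where $v=0$. Thus $|\nabla v|^2=|\dd|v||^2+|\alpha(v)|^2$. The map $p(u):=|u|^{1-m}u^{\otimes m}$ from $L$ to $E$ is Lipschitz on the fibers. For $u\in\asm$ the chain rule gives $v:=p(u)\in W^{1,2}(E)$, $|v|=|u|$ and $\jj(v)=m\,\jj(u)$. Hence
\begin{equation}\label{split}
m^2GL_\eps(u)=F_\eps(v)+m^2\HH^{n-1}(\JJ_u),\qquad F_\eps(v):=\int_M\tfrac12|\alpha(v)|^2+e_\eps(v),
\end{equation}
where $e_\eps(v):=\frac{m^2}2|\dd|v||^2+\frac{m^2}{4\eps^2}(1-|v|^2)^2$. We write $F_\eps(v,U)$ for the same integral when $v$ is a complex function on a planar set $U$.

The curvature $\kappa$ of $E$ is the $2$-form that equals $-\dd\jj(\sigma)$ for every local smooth unit section $\sigma$. The vorticity of a unit section $v\in W^{1,1}(E)$ is
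\[
\omega(v):=\tfrac1{2\pi}(\dd\jj(v)+\kappa).
\]
If $w$ is smooth and transversal to the zero section, then $\omega(w/|w|)$ is its oriented zero set. This belongs to the class $\mathcal C$ of integral $k$-cycles Poincar\'e dual to $c_1(E)$. Let $A_*$ be the least mass in $\mathcal C$ and let $X^{(m)}\subset\mathcal C$ be the set of minimizers. We assume $A_*>0$, since otherwise there are no vortices.

\subsection{Decomposition into scales}

Fix a radial, radially nonincreasing $\varphi\in C^\infty_c(\R^n)$ supported in the closed unit ball. For a function $f$ on $\R^n$ put $\bar f(x''):=\int f\,\dd x'$, and normalize $\varphi$ by $\int_{\R^2}\bar\varphi^2=1$. Write the Fourier transform of $\varphi$ as $\chi(|\xi|)$ and define
\[
\psi(s):=\frac1{2\pi}\int_s^\infty t\chi(t)^2\,\dd t,\qquad\Phi:=\varphi*\varphi,\qquad x\,\Psi(x):=-\frac1{2\pi}\nabla\Phi(x).
\]
The function $\psi$ is nonincreasing, and $\psi(0)=1$ by Plancherel's theorem. The Fourier transform of $\Psi$ is $\psi(|\xi|)$. Moreover $\Psi\ge0$, $\Psi(0)>0$, $\Psi$ vanishes for $|x|\ge2$, and $\int_{\R^k}\Phi(x',0)\,\dd x'=1$. With $\Delta\ge0$ the Hodge Laplacian, let
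\[
K_r:=\chi(r\sqrt\Delta),\qquad P_r:=\psi(r\sqrt\Delta).
\]

\begin{lemma}[Kernels]\label{lem:kernel}
Let $r\le1$. The kernels of $K_r$, $K_r^2$, $P_r$ vanish for $\dist(x,y)$ larger than $r$, $2r$, $2r$, respectively. They equal $r^{-n}\big(f(|x-y|/r)\,\mathrm{Id}+O(r)\big)$ with $f=\varphi,\Phi,\Psi$, and their gradients are $O(r^{-n-1})$. Here forms at different points are compared in $\R^N$.
\end{lemma}

\begin{proof}
As in \cite{CGT}, write the operator as $\int f_1(t)\cos(tr\sqrt\Delta)\,\dd t$, where $f_1$ is the one-dimensional marginal of $f$. The claim on the support is finite speed of propagation. The rest is only an issue for small $r$. In normal coordinates at $y$, dilated by $1/r$, the coefficients of $r^2\Delta$ differ from the Euclidean ones by $O(r)$ in $C^\infty$. By the energy estimates for the wave equation, the rescaled kernel differs from the Euclidean one by $O(r)$ in a fixed negative Sobolev space. The same holds after applying any power of the respective Laplacians, since this amounts to differentiating $f_1$. Elliptic estimates give the bound $O(r)$ in $C^1$.
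\end{proof}

By the spectral theorem,
\begin{equation}\label{calderon}
\mathrm{Id}-P_\delta=\frac1{2\pi}\int_0^\delta r^2K_r^2\Delta\drr .
\end{equation}
Set $\LL_\delta(\alpha):=\frac12\langle\alpha,P_\delta\alpha\rangle\ge0$ and $Q_r(\sigma):=r^2\|K_r\sigma\|_2^2$. Then $\LL_0(\alpha)=\frac12\|\alpha\|_2^2$, and for $0\le\delta<\delta'$
\begin{equation}\label{scales}
\LL_\delta(\alpha)-\LL_{\delta'}(\alpha)=\pi\int_\delta^{\delta'}\Big(Q_r\Big(\frac{\dd\alpha}{2\pi}\Big)+Q_r\Big(\frac{\dd^*\alpha}{2\pi}\Big)\Big)\drr .
\end{equation}

\subsection{Almost minimal cycles}

\begin{definition}
Let $\rho\in(0,\infty]$. An integral $k$-cycle $S$ in $M$ is \emph{$\rho$-minimal} if $\MM(S)\le\MM(S+\partial R)+\MM(R)/\rho$ for every integral $(k+1)$-current $R$ in $M$.
\end{definition}

Let $\Pi_x$ be the projection onto the tangent plane of $S$ at $x$. Comparing $S$ with its images under flows, and using the bound on the second fundamental form of $M$, we get
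\begin{equation}\label{firstvar}
\Big|\int\diver_S\xi\,\dd\|S\|\Big|\le(\rho^{-1}+C)\int|\Pi_x^\perp\xi|\,\dd\|S\|\qquad\text{for }\xi\in C^1(\R^N;\R^N).
\end{equation}
Hence the monotonicity formula and Allard's theorem \cite{All} apply. In particular $\|S\|(B_r(x))\ge cr^k$ for $x\in\spt S$ and $r\le\min\{\rho,1\}$. Every $T\in X^{(m)}$ is $\infty$-minimal and also satisfies $\|T\|(B_r(x))\le Cr^k$. With $d_T:=\dist(\cdot,\spt T)$, a covering argument gives
\begin{equation}\label{tube}
|\{d_T<t\}\cap B_r(x)|\le Ct^2r^k\qquad\text{for }t\le r .
\end{equation}

We measure the density of $S$ by
\[
\Theta_r(y):=r^{-k}\int e^{-|x-y|/r}\,\dd\|S\|(x),\qquad G_r(S):=\int\frac{\Theta_r}{1+\Theta_r}\,\dd\|S\|\ \le\ \MM(S).
\]
Let $g_*$ be the value of $\Theta_r/(1+\Theta_r)$ on a plane of multiplicity one. The following result is proved in Appendix \ref{app}.

\begin{proposition}[One-scale estimate]\label{prop:one}
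There are constants $\Lambda\ge\max\bar\varphi$, $C_0$ and $C$ with the following properties. Let $S$ be $\rho$-minimal, $0<r\le\min\{\rho,1\}$ and $\eta_r:=r+(r/\rho)^2$.
\begin{enumerate}[label=(\roman*)]
\item $r\partial_rG_r(S)\ge-C\eta_r\MM(S)$ and $G_r(S)\ge(g_*-C\eta_r)\MM(S)$.
\item If $S'=S-\partial R$ is also $\rho$-minimal, with $R$ integral, then $|G_r(S)-G_r(S')|\le C\MM(R)/r$.
\item The function $f:=r^2|K_rS|$ satisfies
\[
r^{-2}\int_Mf\min\{f,\Lambda\}\ \ge\ \MM(S)-C_0\,r\partial_rG_r(S)-C\eta_r\MM(S).
\]
\end{enumerate}
\end{proposition}

\section{Statement of the main results}

The set $\lsm$ of \emph{limit sections} consists of those $u\in SBV(L)$ such that
\begin{enumerate}[label=(\roman*)]
\item $|u|=1$ almost everywhere;
\item $(u^+)^{\otimes m}=(u^-)^{\otimes m}$ on $\JJ_u$, and $\HH^{n-1}(\JJ_u)<\infty$;
\item $T_u:=\omega(p(u))$ belongs to $X^{(m)}$.
\end{enumerate}
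The \emph{renormalized energy} of $u\in\lsm$ is
\begin{equation}\label{W}
\ren(u):=\lim_{r\to0}\Big(\frac12\int_{\{d_{T_u}>r\}}|\nabla u|^2-\frac\pi{m^2}A_*|\log r|\Big).
\end{equation}
Lemma \ref{lem:W} shows that the limit exists in $(-\infty,\infty]$. The \emph{core energy} $\gamma_m$ is the constant of \cite{BBH} for $m=1$ and of \cite[Lemma 3.9]{GMM} for $m\ge2$:
\begin{equation}\label{gamma}
m^2\gamma_m:=\lim_{R\to\infty}\Big(\min\big\{F_1(w,D_R):w=x/|x|\text{ on }\partial D_R\big\}-\pi\log R\Big)\in\R .
\end{equation}
We put $GL_0(u):=\ren(u)+\HH^{n-1}(\JJ_u)+\gamma_mA_*$.

\begin{theorem}[$\Gamma$-convergence]\label{thm:main}
We have $GL_\eps\ge\frac\pi{m^2}A_*\leps-C$ on $\asm$, and the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item \emph{Compactness}: Let $u_\eps\in\asm$ satisfy $|u_\eps|\le1$ and
\begin{equation}\label{bound}
GL_\eps(u_\eps)\le\frac\pi{m^2}A_*\leps+C .
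\end{equation}
Then $(\nabla u_\eps)$ is bounded in $L^{2,\infty}$. A subsequence of $(u_\eps)$ converges in $L^1$, and weakly in $SBV^q$ for all $1<q<2$, to some $u\in\lsm$. The cycle $T_u$ has multiplicity one.
\item \emph{$\Gamma$-liminf}: If $u_\eps\in\asm$ and $u_\eps\to u\in\lsm$ in $L^1$, then
\[
\liminf_{\eps\to0}\Big(GL_\eps(u_\eps)-\frac\pi{m^2}A_*\leps\Big)\ge GL_0(u).
\]
\item \emph{$\Gamma$-limsup}: For every $u\in\lsm$ there are $u_\eps\in\asm$ with $u_\eps\to u$ in $L^1$ and
\[
\limsup_{\eps\to0}\Big(GL_\eps(u_\eps)-\frac\pi{m^2}A_*\leps\Big)\le GL_0(u).
\]
\end{enumerate}
\end{theorem}

The condition $|u_\eps|\le1$ is harmless, since truncation does not increase the energy.

\begin{corollary}\label{cor}
The quantity $\inf GL_\eps-\frac\pi{m^2}A_*\leps$ converges to $\inf GL_0\in(-\infty,\infty]$. If the limit is finite, minimizers of $GL_\eps$ converge along subsequences to minimizers of $GL_0$. The limit is finite if $X^{(m)}$ contains a smooth submanifold of multiplicity one, and infinite if $X^{(m)}$ contains no cycle of multiplicity one.
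\end{corollary}

\begin{remark}
For $n=3$ area minimizers are smooth, so the last two cases are exhaustive. When the limit is infinite we do not determine the rate of divergence; compare the $\log\leps$ term in \cite{CJ}. Nor do we claim that every singular minimizer of multiplicity one has finite energy. This is true for divisors, by the next theorem.
\end{remark}

Suppose now that $M$ is K\"ahler with K\"ahler form $\Omega$, that $\kappa$ has type $(1,1)$, and that $\mathcal C$ contains a reduced effective divisor. By Wirtinger's inequality and King's theorem \cite{Kin}, $X^{(m)}$ is the set of effective divisors in $\mathcal C$. Given such a divisor $Y$, the $\partial\bar\partial$-lemma provides a Hermitian metric on $\mathcal O(Y)$ whose Chern connection has curvature $\kappa$. Let $s$ be a holomorphic section with divisor $Y$, let $|\nabla s|$ denote the operator norm, and let $\tau:=\langle\kappa,\Omega\rangle$. We define
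\[
\mathcal K(Y):=\frac12\int_M\tau\log|s|-\pi\int\log|\nabla s|\,\dd\|Y\| .
\]
This does not depend on the normalization of $s$, because $\int_M\tau=2\pi A_*$. We normalize $\dd^c$ by $\dd^c\log|z|=\dd\arg z$.

\begin{theorem}[K\"ahler manifolds]\label{thm:kahler}
In this setting let $u\in\lsm$ and $Y=T_u$.
\begin{enumerate}[label=(\roman*)]
\item The form $\lambda_u:=\jj(p(u))-\dd^c\log|s|$ is closed and $m^2\ren(u)=\mathcal K(Y)+\frac12\|\lambda_u\|_2^2$. We have $\mathcal K(Y)<\infty$ if and only if $Y$ is reduced. Moreover $\inf GL_0<\infty$.
\item Let $m=1$ and let $u$ minimize $GL_0$. Then $Y$ is reduced and minimizes $\mathcal K$ in its linear system. If this system has no base points, the singular set of $Y$ has real codimension at least $8$ in $M$. In particular $Y$ is then smooth for $n\le6$.
\end{enumerate}
\end{theorem}

If $H^1(M;\R)=0$, the form $\lambda_u$ is removed by a change of phase. For $m=1$ we then obtain
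\[
\min GL_\eps=\pi A_*\leps+\min\mathcal K+\gamma_1A_*+o(1).
\]

\section{Proof of $\Gamma$-convergence}

\subsection{Compactness}

Let $v\in C^\infty(E)$ with $|v|\le1$, and let $\alpha=\alpha(v)$. We set
\[
\tilde\alpha:=(1-\eps^2|\alpha|^2)_+\,\alpha,\qquad \mathcal B_\eps(v):=\int_Me_\eps(v)+\tfrac12\min\{\eps^2|\alpha|^4,|\alpha|^2\},
\]
so that
\begin{equation}\label{tilde}
F_\eps(v)\ge\tfrac12\|\tilde\alpha\|_2^2+\mathcal B_\eps(v).
\end{equation}

\begin{definition}
A $1$-form $\alpha\in L^2$ is \emph{$(\eps,B)$-quantized} if there are $J\in\mathcal C$ and a $1$-form $\beta$ with
\[
\dd(\alpha-\beta)+\kappa=2\pi J,\qquad\MM(J)\le B,\qquad\int_M|\beta|^{4/3}\le\eps^{2/3}B .
\]
\end{definition}

\begin{lemma}[The vortex cycle]\label{lem:cycle}
Both $\alpha$ and $\tilde\alpha$ are $(\eps,C\mathcal B_\eps(v))$-quantized. One can take for $J$ the zero set of a smooth transversal section $w$, and for $\beta$ the difference between the form and $\jj(w/|w|)$.
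\end{lemma}

\begin{proof}
We use the averaging argument of \cite{HKL}. Choose smooth sections $\sigma_1,\dots,\sigma_q$ of $E$ with $\sum|\sigma_l|^2=1$. Let $0\le\zeta\le1$ be smooth, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,1]$. For $y\in\C^q$ with $|y|<\frac18$ put $w_y:=v-\zeta(|v|)\sum y_l\sigma_l$. Where $|v|\ge\frac14$ we have $|w_y|\ge\frac18$. Elsewhere $y\mapsto w_y(x)$ is an affine Riemannian submersion to the fiber. Thus $\int|w_y(x)|^{-4/3}\dd y\le C$, and $w_y$ is transversal for almost every $y$ by Sard's theorem. Let $O:=\{|v|<\frac12\}$. Averaging in $y$ and using the coarea formula, we find a transversal $w=w_y$ with
\[
\MM(J)\le C\int_O(1+|\nabla v|)^2,\qquad\int_O|\jj(w/|w|)|^{4/3}\le C\int_O(1+|\nabla v|)^{4/3}.
\]
On $O$ the function $|\nabla v|^2+\eps^{-2}$ is bounded by a multiple of the integrand of $\mathcal B_\eps$. Since $t^{4/3}\le\eps^{2/3}(t^2+\eps^{-2})$, this proves the bound on $\MM(J)$ and the bound on $\beta$ in $O$.

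Outside $O$ we have $w=v$, hence $|\alpha-\jj(w/|w|)|\le2(1-|v|)|\alpha|$. With $t=\eps|\alpha|$, the remaining bounds follow from
\[
\big((1-|v|)t\big)^{4/3}\le(1-|v|)^2+\min\{t^4,t^2\},\qquad(\eps|\alpha-\tilde\alpha|)^{4/3}\le\min\{t^4,t^2\}.\qedhere
\]
\end{proof}

Let now $\alpha$ be any $(\eps,B)$-quantized form. With $f_\alpha:=r^2|K_r\dd\alpha|/2\pi$ we define the truncated energy at scale $r$,
\[
\hat Q_r:=r^{-2}\int_Mf_\alpha^2-(f_\alpha-\Lambda)_+^2\ \le\ Q_r(\dd\alpha/2\pi).
\]
We also use the flat norm with length parameter $\rho$,
\[
\mathbb F(\rho):=\min\{\MM(S)+\MM(R)/\rho:\ J=S+\partial R,\ S\text{ and }R\text{ integral}\}\in[A_*,B].
\]
It is nonincreasing in $\rho$, and every optimal $S$ is $\rho$-minimal. Given $r_0\ge\eps$ we set
\[
r_l:=e^lr_0,\qquad\rho_l:=(l+1)^{3/4}r_{l+1},\qquad\phi_l:=\mathbb F(\rho_l),\qquad\delta_l:=\phi_l-\phi_{l+1},
\]
and we choose an optimal pair $(S_l,R_l)$ for $\rho_l$. Testing $\mathbb F(\rho_{l+1})$ with this pair gives
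\begin{equation}\label{Rl}
\MM(R_l)\le2\rho_l\delta_l,\qquad\max\{A_*,\phi_l-2\delta_l\}\le\MM(S_l)\le\phi_l .
\end{equation}
Since $\phi_b\ge A_*$, summation by parts gives
\begin{equation}\label{abel}
\sum_{l<b}(l+1)\delta_l\le\sum_{l<b}(\phi_l-A_*).
\end{equation}

\begin{lemma}[Summation over scales]\label{lem:sum}
For integers $0\le a<b$ with $r_b\le1$,
\begin{equation}\label{sum}
\begin{aligned}
\int_{r_a}^{r_b}\hat Q_r\drr\ \ge\ &\sum_{l=a}^{b-1}\big(\phi_l-C(l+1)^{3/4}\delta_l\big)-C_0\big(G_{r_b}(S_{b-1})-g_*A_*\big)\\
&-C\phi_0\big((a+1)^{-1/2}+r_b\big)-CB(\eps/r_a)^{1/2}.
\end{aligned}
\end{equation}
In particular, for a constant $C_1$,
\begin{equation}\label{crude}
\int_{r_0}^{r_b}\hat Q_r\drr\ \ge\ bA_*+\frac12\sum_{l<b}(\phi_l-A_*)-C_1\phi_0-CB(\eps/r_0)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $r\in[r_l,r_{l+1}]$, $f:=r^2|K_rS_l|$ and $g:=\min\{f,\Lambda\}$. Pointwise,
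\[
f_\alpha^2-(f_\alpha-\Lambda)_+^2\ge2gf_\alpha-g^2\ge gf-2g|f-f_\alpha| .
\]
We have $\dd\alpha/2\pi-S_l=\partial R_l+(\dd\beta-\kappa)/2\pi$ and $\|g\|_1+\|g\|_4^4\le Cr^2\MM(S_l)$. By Lemma \ref{lem:kernel}, $\|K_r\partial R_l\|_1\le C\MM(R_l)/r$ and $\|K_r\dd\beta\|_{4/3}\le C\|\beta\|_{4/3}/r$. H\"older's inequality yields
\begin{equation}\label{transfer}
\hat Q_r\ge r^{-2}\int_Mfg-C\MM(R_l)/r-CB(\eps/r)^{1/2}-Cr^2\MM(S_l).
\end{equation}
We apply Proposition \ref{prop:one}(iii), in which $\eta_r\le r+(l+1)^{-3/2}$, and use \eqref{Rl}:
\begin{align*}
\int_{r_l}^{r_{l+1}}\hat Q_r\drr\ \ge\ &\phi_l-C(l+1)^{3/4}\delta_l-C_0\big(G_{r_{l+1}}(S_l)-G_{r_l}(S_l)\big)\\
&-C\phi_0\big((l+1)^{-3/2}+r_l\big)-CB(\eps/r_l)^{1/2}.
\end{align*}
By Proposition \ref{prop:one}(ii) and \eqref{Rl}, $|G_{r_{l+1}}(S_l)-G_{r_{l+1}}(S_{l+1})|\le C(l+1)^{3/4}(\delta_l+\delta_{l+1})$. Hence the terms with $G$ telescope, up to errors of the kind already present. Bounding $G_{r_a}(S_a)$ from below by Proposition \ref{prop:one}(i), we obtain \eqref{sum}.

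For \eqref{crude} take $a=0$. Then use $G_{r_b}(S_{b-1})\le\phi_0$, $\sum\delta_l\le\phi_0$, \eqref{abel}, and the fact that $C(l+1)^{3/4}-\frac12(l+1)$ is bounded above.
\end{proof}

\begin{proposition}[Lower bound up to a constant]\label{prop:lower}
For $v\in C^\infty(E)$ with $|v|\le1$,
\[
F_\eps(v)\ge\pi A_*\leps+\tfrac12\mathcal B_\eps(v)-C .
\]
\end{proposition}

\begin{proof}
We apply \eqref{crude} to $\tilde\alpha$, with $B=C\mathcal B_\eps(v)$. Fix an integer $l_0\ge2C_1$ and let $q:=\rho_{l_0}/r_0$, which is a constant larger than $2$. Given an integer $I\ge1$, one of the radii $r_0=q^l\eps$, $I\le l<2I$, satisfies $\mathbb F(r_0)-\mathbb F(qr_0)\le B/I$. Let $b:=\lfloor\log(1/r_0)\rfloor$. If $\eps$ is small, depending on $I$, then $b\ge l_0$ and
\[
\frac12\sum_{l<b}(\phi_l-A_*)\ge C_1(\phi_{l_0}-A_*)\ge C_1(\phi_0-B/I-A_*).
\]
By \eqref{scales} and \eqref{crude},
\[
\tfrac12\|\tilde\alpha\|_2^2\ge\pi A_*\leps-C(I^{-1}+q^{-I/2})\,\mathcal B_\eps(v)-CI .
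\]
We fix $I$ large and conclude by \eqref{tilde}. For $\eps$ bounded away from zero the claim follows from \eqref{tilde} alone.
\end{proof}

By density, truncation and \eqref{split}, this proves the first assertion of Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $v_\eps$ be smooth sections with $|v_\eps|\le1$ that differ from $p(u_\eps)$ by at most $\eps$, both in $W^{1,2}$ and in the energy $F_\eps$. By Proposition \ref{prop:lower} we have $\mathcal B_\eps(v_\eps)+\HH^{n-1}(\JJ_{u_\eps})\le C$. So $\alpha_\eps:=\alpha(v_\eps)$ is $(\eps,C)$-quantized, with $J_\eps$ and $\beta_\eps$ as in Lemma \ref{lem:cycle}. From now on the notation of Lemma \ref{lem:sum} refers to $\alpha_\eps$ and $r_0=\eps$. Comparing \eqref{crude} with \eqref{bound}, and using \eqref{abel}, we get
\begin{gather}
\sum_{l<b}(l+1)\delta_l\le C,\qquad\phi_{b-1}\le A_*+C/b\qquad\text{for }1\le b\le\leps,\label{phi}\\
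\frac12\|\alpha_\eps\|_2^2-\pi\int_\eps^1\hat Q_r\drr\le C .\label{deficit}
\end{gather}

\emph{Step 1 (Bound in $L^{2,\infty}$):}
Write $r^2K_r\dd\alpha_\eps/2\pi=\sigma_r+\sigma_r'$, where $\sigma_r$ is the truncation at length $\Lambda$ for $r\ge\eps$ and $\sigma_r=0$ for $r<\eps$. Let $\sigma''_r:=r^2K_r\dd^*\alpha_\eps/2\pi$. By \eqref{scales}, the left-hand side of \eqref{deficit} equals
\[
\LL_1(\alpha_\eps)+\pi\int_0^1r^{-2}\big(\|\sigma_r'\|_2^2+\|\sigma_r''\|_2^2\big)\drr .
\]
In particular the exact part in the Hodge decomposition of $\alpha_\eps$ is bounded in $L^2$. By \eqref{calderon},
\[
\alpha_\eps=P_1\alpha_\eps+\int_0^1(\dd^*K_r\sigma_r'+\dd K_r\sigma_r'')\drr+\int_\eps^1\dd^*K_r\sigma_r\drr .
\]
The first term is bounded in $L^2$. So is the second, as one sees by pairing it with a test form and applying \eqref{scales} to the latter. For the third we note that
\[
\|\sigma_r\|_{4/3}^{4/3}\le C\|r^2K_rJ_\eps\|_1+C\|r^2K_r(\dd\beta_\eps-\kappa)\|_{4/3}^{4/3}\le Cr^2 .
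\]
Thus $\|\dd^*K_r\sigma_r\|_\infty\le C/r$ and $\|\dd^*K_r\sigma_r\|_{4/3}\le Cr^{1/2}$. Given $t>0$, the integral over $r>2C/t$ is at most $t/2$ pointwise. The integral over the other radii has $L^{4/3}$-norm $O(t^{-1/2})$. So the third term exceeds $t$ on a set of measure $O(t^{-2})$. Since $\dd|v_\eps|$ is bounded in $L^2$, both $\nabla v_\eps$ and $\nabla u_\eps$ are bounded in $L^{2,\infty}$.

\emph{Step 2 (The limit):}
We apply Ambrosio's compactness theorem in local trivializations. A subsequence of $(u_\eps)$ converges as stated to a unit section $u$, with
\begin{equation}\label{jump}
\HH^{n-1}(\JJ_u)\le\liminf_{\eps\to0}\HH^{n-1}(\JJ_{u_\eps}).
\end{equation}
Moreover $v_\eps\rightharpoonup v:=p(u)$ in $W^{1,q}$ for $q<2$, which gives the condition on the traces of $u$. It follows that $\alpha_\eps\rightharpoonup\jj(v)$ in $L^q$, and therefore $J_\eps\rightharpoonup T_u$. By the Federer--Fleming theorem this convergence holds in the integral flat norm, and $T_u\in\mathcal C$.

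Fix $\delta\in(0,1]$ and let $b:=\lfloor\log(\delta/\eps)\rfloor$. By \eqref{Rl} and \eqref{phi}, $\MM(R_{b-1})\le Cb^{-1/4}\to0$ and $\MM(S_{b-1})\to A_*$. Hence $S_{b-1}\rightharpoonup T_u$, $T_u\in X^{(m)}$, and
\begin{equation}\label{Sconv}
\|S_{b-1}\|\rightharpoonup\|T_u\| .
\end{equation}
Thus $u\in\lsm$. By Step 1, the exact part of $\jj(v)$ belongs to $L^2$. That $T_u$ has multiplicity one will be shown in the proof of (ii).
\end{proof}

The next lemma involves the constant
\[
c_\Psi:=\frac12\int_{\R^2}\alpha_0\cdot\big(\alpha_0\mathbf 1_{\{|x|>1\}}-\bar\Psi*\alpha_0\big)=\pi\int_{\R^2}\bar\Psi(x)\log|x|\,\dd x .
\]
The first integrand vanishes outside $D_2$ by the mean value property. The second equality is an integration by parts.

\begin{lemma}[Existence of the renormalized energy]\label{lem:W}
Let $u\in\lsm$, $T=T_u$, and write $\jj(p(u))=j_0+\dd\vartheta$ with $\dd^*j_0=0$. The limit \eqref{W} exists in $(-\infty,\infty]$. It is infinite unless $\dd\vartheta\in L^2$ and $T$ has multiplicity one. If $\dd\vartheta\in L^2$, then
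\begin{equation}\label{WL}
m^2\ren(u)=\lim_{\delta\to0}\big(\LL_\delta(\jj(p(u)))-\pi A_*|\log\delta|\big)+c_\Psi A_* ,
\end{equation}
and this is finite if $T$ is a smooth submanifold of multiplicity one.
\end{lemma}

\begin{proof}
\emph{Step 1 (The exact part):}
Suppose that the expression in \eqref{W} is bounded above along a sequence $r=\eps\to0$. By \eqref{tube}, the sections $\min\{(d_T/\eps-1)_+,1\}\,u$ satisfy \eqref{bound}. The previous proof shows that $\dd\vartheta\in L^2$. We may therefore assume this from now on.

\emph{Step 2 (Comparison of the two cut-offs):}
We have $\dd j_0=2\pi T-\kappa$. The gradient of the Green kernel is $O(|x-y|^{1-n})$, so the upper density bound for $T$ gives
\begin{equation}\label{j0}
|j_0|\le C/d_T .
\end{equation}
Let $V_\delta:=j_0\mathbf 1_{\{d_T>\delta\}}-P_\delta j_0$. By \eqref{j0} and \eqref{tube}, $|V_\delta|\le C/\delta$. Since $\Delta j_0=-\dd^*\kappa$ outside $\spt T$, formula \eqref{calderon} gives $|V_\delta|\le C\delta^2$ on $\{d_T>2\delta\}$. Hence $V_\delta\rightharpoonup0$ in $L^2$, and
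\[
\frac12\int_{\{d_T>\delta\}}|\jj(p(u))|^2-\LL_\delta(\jj(p(u)))=\frac12\int_{\{d_T\le2\delta\}}\langle j_0,V_\delta\rangle+o(1)=\int I_\delta\,\dd\|T\|+o(1),
\]
where
\[
I_\delta(z):=\frac12\int_{B_{3\delta}(z)\cap\{d_T\le2\delta\}}\frac{\langle j_0,V_\delta\rangle(x)}{\|T\|(B_{3\delta}(x))}\,\dd x
\]
is uniformly bounded.

Let $z$ be a point where $T$ has a tangent plane $\{x''=0\}$, of multiplicity $\theta(z)$. Under dilation by $1/\delta$ the support of $T$ converges to this plane, by the lower density bound. The rescalings of $j_0$ are bounded in $L^{3/2}_{\rm loc}$ and converge along subsequences, locally uniformly off the plane. Any limit is coclosed, has the same differential as $\theta(z)\alpha_0(x'')$, and is $O(1/|x''|)$. By Liouville's theorem it equals $\theta(z)\alpha_0(x'')$. Therefore $I_\delta(z)\to c_\Psi\theta(z)$, and the difference above converges to $c_\Psi\int\theta\,\dd\|T\|$.

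\emph{Step 3 (Existence of the limit):}
By \eqref{scales},
\[
\LL_\delta(\jj(p(u)))-\pi A_*|\log\delta|=\LL_\delta(\dd\vartheta)+\LL_1(j_0)+\pi\int_\delta^1\big(Q_r(T)-A_*+O(r^2)\big)\drr .
\]
By Proposition \ref{prop:one}(i) with $\rho=\infty$, the function $\partial_rG_r(T)$ is integrable on $(0,1)$. By (iii), the negative part of $Q_r(T)-A_*$ is then integrable with respect to $\dd r/r$. So the limit exists in $(-\infty,\infty]$. By Lemma \ref{lem:kernel} and dominated convergence,
\[
Q_r(T)=\int\langle r^2K_r^2T,\vec T\rangle\,\dd\|T\|\longrightarrow\int\theta\,\dd\|T\| .
\]
Hence the limit is infinite unless $\theta=1$ almost everywhere, and \eqref{WL} holds in both cases. If $T$ is smooth with multiplicity one, then $Q_r(T)=A_*+O(r)$.
\end{proof}

\subsection{$\Gamma$-liminf}

We start with a planar estimate for the high-frequency part of the energy. Let $h\in(0,1)$. A \emph{planar configuration} consists of
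\begin{itemize}
\item a finite sum $\nu$ of Dirac masses with integer weights, such that $\nu(\R^2)\ne0$;
\item a map $v\in W^{1,2}(U;\C)$ with $|v|\le1$, where $U:=\{\dist(\cdot,\spt\nu)<6\}$;
\item $1$-forms $\alpha\in L^2(\R^2)$ and $\beta$ with $\alpha=\alpha(v)$ and $\dd(\alpha-\beta)=2\pi\nu$ in $U$.
\end{itemize}
We set
\begin{gather*}
\mathcal Q(\alpha):=\tfrac12\langle\alpha,\alpha-\bar\Psi*\alpha\rangle=\tfrac14\iint\bar\Psi(x-y)|\alpha(x)-\alpha(y)|^2,\\
H:=\int_Ue_h(v)+\mathcal Q(\alpha),\qquad\mathcal N:=|\nu|(\R^2)+\int_Uh^{-2/3}|\beta|^{4/3}+(|\alpha|-1)_+^{4/3}.
\end{gather*}
Let $\Gamma(h,\eta)$ be the infimum of $H+\eta\mathcal N$ over all planar configurations.

\begin{lemma}[Planar cores]\label{lem:planar}
For every $\eta>0$ we have $\displaystyle\liminf_{h\to0}\big(\Gamma(h,\eta)-\pi|\log h|\big)\ge m^2\gamma_m+c_\Psi$.
\end{lemma}

\begin{proof}
\emph{Step 1 (A rough bound):}
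We claim that $H\ge\pi|\log h|-C\log(2\mathcal N)$. Regard $\nu$ as a collection of unit charges, and join some pairs of opposite charges by segments. Let $\phi(r)\in[1,\mathcal N]$ be the minimum of the number of unmatched charges plus $r^{-1}$ times the total length. As in \eqref{Rl}, the second summand of an optimal matching is at most $2(\phi(r)-\phi(2r))$. Unmatched charges of opposite sign are at distance at least $2r$, so they do not cancel under convolution with $\bar\varphi(\cdot/r)$. Each of them therefore contributes at least $1$ to the first term on the right of the planar version of \eqref{transfer}. We get, for $r\le1$,
\[
Q_r(\dd\alpha/2\pi)\ge\phi(r)-C\big(\phi(r)-\phi(2r)\big)-C\mathcal N(h/r)^{1/2}.
\]
We integrate with respect to $\dd r/r$ over $h\mathcal N^2<r<1$, where the last term has bounded integral. On $\{\phi<2\}$ the second term has bounded integral. On $\{\phi\ge2\}$ the first two terms add up to at least $1$, unless $\phi(2r)\le(1-\frac1{2C})\phi(r)$. The latter radii have logarithmic measure $O(\log\mathcal N)$, and there we use $Q_r\ge0$. The claim follows from the planar version of \eqref{scales}.

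\emph{Step 2 (Compactness):}
Take $h\to0$ and configurations with $H+\eta\mathcal N\le\pi|\log h|+C$. We may pass to subsequences freely. By Step 1, $\mathcal N$ is bounded. Group together the atoms whose mutual distances tend to zero. One group has nonzero charge, and we translate one of its atoms to the origin. Then $\alpha\rightharpoonup\alpha_\infty$ in $L^{4/3}(D_6)$, $\jj(v)-\alpha\to0$ in $L^1(D_6)$, and $\dd\alpha_\infty=2\pi\nu_\infty$, where $\nu_\infty$ is a sum of integer Dirac masses with $\nu_\infty(\{0\})\neq0$.

Write $\alpha^\sigma:=\alpha\mathbf 1_{\{|x|>\sigma\}}$. Since $\|\alpha\|_{L^1(D_\sigma)}\le C\sigma^{1/2}$ for $\sigma\leq6$, we have
\begin{equation}\label{Hsplit}
H\ge F_h(v,D_\sigma)+\mathcal Q(\alpha^\sigma)-C\sigma^{1/2}\qquad\text{for }\sigma\le4 .
\end{equation}
In particular $F_h(v,D_4)\le\pi|\log h|+C$. The functional $F_h$ dominates the usual Ginzburg--Landau energy, so the classical lower bound \cite{Jer,San,AP} applies. It states that
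\[
\liminf_{h\to0}\big(F_h(v,x+D_\sigma)-\pi|\nu_\infty(\{x\})|\log(\sigma/h)\big)\ge-C
\]
for $x\in D_4$ and small $\sigma$, with $C$ independent of $\sigma$. Hence $\nu_\infty=\pm\delta_0$ in $D_4$, and by conjugation we may take the sign $+$. Moreover
\begin{equation}\label{annulus}
\limsup_{h\to0}F_h(v,D_4\setminus D_\sigma)\le\pi|\log\sigma|+C .
\end{equation}

\emph{Step 3 (Outside the core):}
Let $\sigma<1$ and $V:=\alpha_0^\sigma-\bar\Psi*\alpha_0^\sigma$. This form is bounded, coclosed and supported in $D_3$, and $|V|\le C$ on $D_\sigma$. It is therefore orthogonal to the closed form $\alpha_\infty-\alpha_0$. From $\mathcal Q(\alpha^\sigma-\alpha_0^\sigma)\ge0$ we get
\[
\liminf_{h\to0}\mathcal Q(\alpha^\sigma)\ge\langle\alpha_\infty^\sigma,V\rangle-\tfrac12\langle\alpha_0^\sigma,V\rangle\ge\tfrac12\langle\alpha_0^\sigma,V\rangle-C\sigma^{1/2}\ge\pi|\log\sigma|+c_\Psi-C\sigma^{1/2}.
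\]

\emph{Step 4 (Inside the core):}
Fix $t\in(0,1)$. By \eqref{annulus}, $v$ converges weakly in $W^{1,2}_{\rm loc}(D_4\setminus\{0\})$ to a unit field of degree one. By \eqref{annulus} and Fatou's lemma there are $\sigma<t$ and a subsequence for which the energy on $\partial D_\sigma$ is at most $(\pi+t)/\sigma$, and the convergence is uniform on this circle. There we write $v=|v|e^{i(\theta+\vartheta)}$, where $\theta$ is the polar angle and $\vartheta$ is periodic. The energy bound gives, for small $h$,
\[
\int_0^{2\pi}|\partial_\theta\vartheta|^2+|\partial_\theta|v||^2+\frac{\sigma^2}{h^2}(1-|v|)^2\,\dd\theta\le Ct .
\]
In $D_{2\sigma}\setminus D_\sigma$ we interpolate linearly between $|v|$ and $1$, and between $\vartheta$ and its mean. This costs at most $\pi\log2+Ct$, and the new boundary value is a rotation of $x/|x|$. By \eqref{gamma},
\[
F_h(v,D_\sigma)\ge\pi\log(\sigma/h)+m^2\gamma_m-Ct-o(1).
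\]
We insert this and Step 3 into \eqref{Hsplit} and let $t\to0$.
\end{proof}

\begin{lemma}[Cores on the manifold]\label{lem:core}
Let $v_\eps$ be as in the proof of Theorem \ref{thm:main}(i), and suppose that $T=T_u$ has multiplicity one. Then, with $C$ independent of $h\in(0,1)$ and $\eta>0$,
\[
\liminf_{\eps\to0}\big(F_\eps(v_\eps)-\LL_{\eps/h}(\alpha_\eps)\big)\ge A_*\Gamma(h,\eta)-C\eta .
\]
\end{lemma}

\begin{proof}
We may assume that the lower limit is a finite limit. Let $r:=\eps/h$. Since $r\|\alpha_\eps\|_2^2\to0$, Lemma \ref{lem:kernel} gives
\begin{equation}\label{high}
F_\eps(v_\eps)-\LL_r(\alpha_\eps)=\int_Me_\eps(v_\eps)+\frac14\iint r^{-n}\Psi\Big(\frac{|x-y|}r\Big)|\alpha_\eps(x)-\alpha_\eps(y)|^2+o(1).
\end{equation}
Both integrands are nonnegative.

\emph{Step 1 (Passing to coordinates):}
Fix $t>0$. By Allard's theorem $\|T\|$-almost every point is regular. By Vitali's theorem there are finitely many disjoint coordinate cylinders $U'\times D_s$, with $U'\subset\R^k$ a ball, such that the charts are $(1+t)$-bi-Lipschitz, $T$ is the oriented plane $U'\times\{0\}$ in each of them, and $\sum|U'|\ge A_*-Ct$.

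Passing to the Euclidean metric of a chart changes the kernel in \eqref{high} by at most $Ctr^{-n}\mathbf 1_{\{|x-y|\le3r\}}$. The double integral with kernel $r^{-n}\mathbf 1_{\{|x-y|\le3r\}}$ is at most $C$ times the one with kernel $r^{-n}\Psi((x-y)/r)$. To see this, subdivide the segment $[x,y]$ in the convex cylinder and use $\Psi(0)>0$. So the change of metric costs a factor $1-Ct$ and an error $o(1)$.

Trivialize $E$ by a smooth unit section $\sigma$. The forms $\alpha_\eps^0$, $\beta^0_\eps$ computed with the flat connection are $\alpha_\eps-|v_\eps|\jj(\sigma)$ and $\beta_\eps+(1-|v_\eps|)\jj(\sigma)$. The double integral of $|v_\eps|\jj(\sigma)$ is $O(r^2)$, because $\dd|v_\eps|$ is bounded in $L^2$. Let $0\le\zeta\le1$ be a cut-off in the cylinder, equal to $1$ on $U''\times D_{s/2}$, with $|U''|\ge(1-t)|U'|$. Replacing $\alpha_\eps$ by $\zeta\alpha^0_\eps$, extended by zero, increases the double integral by at most $o(1)$.

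\emph{Step 2 (Slicing):}
The second term in \eqref{high} has now become one half of the quadratic form with Fourier multiplier $1-\psi(r|\xi|)$. Since $\psi$ is nonincreasing,
\[
1-\psi(r|\xi|)\ge1-\psi(r|\xi''|).
\]
We discard the $x'$-components of all forms and dilate each slice $\{x'\}\times\R^2$ by $1/r$. Then the right-hand side of \eqref{high} is at least $(1-Ct)\sum\int_{U''}H_\eps(x')\,\dd x'-o(1)$. Here $H_\eps(x')$ and $\mathcal N_\eps(x')$ denote the quantities $H$ and $\mathcal N$ of the slices of $v_\eps$, $\zeta\alpha^0_\eps$, $\beta^0_\eps$ and $J_\eps$, with $U$ replaced by the dilation of $D_{s/2}$. By Lemma \ref{lem:cycle} and the bound in $L^{2,\infty}$,
\[
\sum\int_{U''}\mathcal N_\eps\le C\Big(\MM(J_\eps)+\eps^{-2/3}\int_M|\beta_\eps|^{4/3}+r^{-2/3}\int_{\{|\alpha_\eps|>1/(4r)\}}|\alpha_\eps|^{4/3}\Big)+o(1)\le C .
\]

Since $J_\eps\to T$ in the flat norm, along a subsequence the slices of $J_\eps$ converge to $\delta_0$ for almost every $x'$. Fix such an $x'$ and a further subsequence along which $\mathcal N_\eps(x')$ is bounded. We may assume that the atoms of the slices converge, and we choose a circle around the origin in $D_{s/2}$ that avoids the limits. For small $\eps$ the atoms inside have total charge one and are at distance more than $6r$ from the circle. They define a planar configuration, whence $\liminf(H_\eps+\eta\mathcal N_\eps)(x')\ge\Gamma(h,\eta)$. We conclude by Fatou's lemma and let $t\to0$.
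\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
We may assume $|u_\eps|\le1$ and \eqref{bound}, and we use the notation of the proof of (i). We may also assume that $F_\eps(v_\eps)-\pi A_*\leps$ converges to some $\ell\in\R$. In view of \eqref{split} and \eqref{jump}, we have to show that $\ell\ge m^2\ren(u)+m^2\gamma_mA_*$.

Fix an integer $a\ge0$ and $\delta\in(0,1]$, and let $b:=\lfloor\log(\delta/\eps)\rfloor$. Along a subsequence $r_b\to\delta'\in[\delta/e,\delta]$. We split $F_\eps(v_\eps)-\pi A_*\leps$ as
\[
\big[F_\eps(v_\eps)-\LL_{r_a}(\alpha_\eps)-\pi A_*a\big]+\big[\LL_{r_a}(\alpha_\eps)-\LL_{r_b}(\alpha_\eps)-\pi A_*(b-a)\big]+\big[\LL_{r_b}(\alpha_\eps)-\pi A_*|\log r_b|\big].
\]
The third bracket converges, since $P_r$ is smoothing. For the second we use \eqref{scales}, \eqref{sum} and \eqref{Sconv}. By \eqref{phi}, $\sum_{a\le l<b}(l+1)^{3/4}\delta_l\le C(a+1)^{-1/4}$. Let $\ell_a$ be the lower limit of the first bracket. With $T=T_u$ and $v=p(u)$ we obtain
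\begin{equation}\label{final}
\ell\ge\ell_a-\pi C_0\big(G_{\delta'}(T)-g_*A_*\big)-C(a+1)^{-1/4}-C\delta+\LL_{\delta'}(\jj(v))-\pi A_*|\log\delta'| .
\end{equation}

First take $a=0$, so that $\ell_0\ge0$, and let $\delta\to0$. The exact part of $\jj(v)$ is in $L^2$, so \eqref{WL} shows that $\ren(u)<\infty$. By Lemma \ref{lem:W}, $T$ has multiplicity one. This completes the proof of (i).

Consequently $G_{\delta'}(T)\to g_*A_*$ as $\delta\to0$, by dominated convergence. For every $a\ge1$, \eqref{final}, \eqref{WL} and Lemma \ref{lem:core} give
\[
\ell\ge A_*\big(\Gamma(e^{-a},\eta)-\pi a\big)-C\eta-C(a+1)^{-1/4}+m^2\ren(u)-c_\Psi A_* .
\]
We let $a\to\infty$, apply Lemma \ref{lem:planar}, and finally let $\eta\to0$.
\end{proof}

\subsection{$\Gamma$-limsup}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
If $\ren(u)=\infty$, any smooth approximation will do. Otherwise $T=T_u$ has multiplicity one, and $v=p(u)$ satisfies $\jj(v)=j_0+\dd\vartheta$ with $\dd\vartheta\in L^2$ and \eqref{j0}.

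\emph{Step 1 (The profile):}
Fix $\eta>0$. By \eqref{gamma} there are $R>0$ and a smooth map $w\colon\R^2\to\C$ such that $w=x/|x|$ outside $D_R$, zero is a regular value of $w$, and $F_1(w,D_R)\le\pi\log R+m^2\gamma_m+\eta$. By the coarea formula, the preimage of almost every ray under $w\bar x/|x|$ has finite length. Cutting along such a ray, we find $z\in SBV_{\rm loc}(\R^2;\C)$ with $p(z)=w\bar x/|x|$, $z=1$ outside $D_R$, and $\HH^1(\JJ_z)<\infty$.

\emph{Step 2 (The construction):}
Fix $t>0$. In the regular part of $\spt T$ choose finitely many disjoint closed balls, with Fermi coordinates $(x',x'')$ around each. Choose a cut-off $0\le\zeta(x')\le1$ supported in their interiors. We can arrange that the interior $\Sigma'$ of $\{\zeta=1\}$ satisfies $\|T\|(M\setminus\Sigma')<t$.

Let $\tilde v:=\overline{x''}\,v/|x''|$. The form $j_0-\dd\arg x''$ has differential $-\kappa$ and codifferential $O(1/|x''|)$. So it belongs to $W^{1,q}_{\rm loc}$ for all $q<2$. By the Sobolev embedding, $\tilde v\in W^{1,2}$ near $\spt\zeta$.

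Put $\lambda_\eps:=\min\{(d_T/\eps-R)_+,1\}$ and $N_\eps:=\{d_T<(R+1)\eps\}$, and define
\[
u_\eps:=\begin{cases}\big(\zeta+(1-\zeta)\lambda_\eps\big)\,z(x''/\eps)\,u&\text{in the part of $N_\eps$ over the balls,}\\ \lambda_\eps u&\text{elsewhere.}\end{cases}
\]
The two expressions agree where $\zeta=0$ and where $\lambda_\eps=1$. In the first region $p(u_\eps)=(\zeta+(1-\zeta)\lambda_\eps)\,w(x''/\eps)\,\tilde v$. Hence $u_\eps\in\asm$, $u_\eps\to u$ in $L^1$, and $\HH^{n-1}(\JJ_{u_\eps})\le\HH^{n-1}(\JJ_u)+O(\eps)$.

\emph{Step 3 (The energy):}
We split $F_\eps(p(u_\eps))$ into three parts. By \eqref{W}, the complement of $N_\eps$ contributes
\[
m^2\ren(u)+\pi A_*\big(\leps-\log(R+1)\big)+o(1).
\]
The part of $N_\eps$ over $\Sigma'$ contributes at most $A_*(\pi\log(R+1)+m^2\gamma_m+\eta)+o(1)$, since $\nabla\tilde v\in L^2$. The rest of $N_\eps$ lies within distance $(R+1)\eps$ of the compact set $\spt T\setminus\Sigma'$. By the lower density bound its volume is at most $C_w\eps^2(t+o(1))$. There the energy density is bounded by $C_w\eps^{-2}$ plus a fixed integrable function, where $C_w$ depends on $w$ and $R$ but not on $t$. So this part contributes at most $C_w^2t+o(1)$. We let $t\to0$, then $\eta\to0$, and take a diagonal sequence.
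\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Only the finiteness for a smooth $T\in X^{(m)}$ of multiplicity one needs an argument. Since $T$ is dual to $c_1(E)$, it is the zero set of a transversal section $w$ of $E$. Multiplying $w/|w|$ by a phase, we get a unit section $v\in W^{1,1}(E)$ with $\omega(v)=T$ and $\dd^*\jj(v)=0$. We divide $M$ into finitely many cells over which $L$ is trivial, and take an $m$-th root of $v$ in each of them as in Step 1 above. This gives $u\in\lsm$ with $p(u)=v$, and $\ren(u)<\infty$ by Lemma \ref{lem:W}.
\end{proof}

\section{Proof of the results on K\"ahler manifolds}

In this section $\DD:=-\Delta$ on functions, and $\DD_t$ is the corresponding operator on a submanifold $Y_t$. The Poincar\'e--Lelong formula reads $\dd\dd^c\log|s|=2\pi Y-\kappa$. Its trace is $\DD\log|s|=2\pi\|Y\|-\tau$.

\begin{proof}[Proof of Theorem \ref{thm:kahler}(i)]
By the Poincar\'e--Lelong formula $\lambda_u$ is closed. By the K\"ahler identities $\dd^c\log|s|$ is coexact, and $P_\delta$ commutes with the complex structure. If $\lambda_u\notin L^2$, then $\ren(u)=\infty$ by Lemma \ref{lem:W}. Otherwise
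\[
\LL_\delta(\jj(p(u)))-\pi A_*|\log\delta|=\LL_\delta(\lambda_u)+\frac12\int_M\tau P_\delta\log|s|-\pi\int\big(P_\delta\log|s|-\log\delta\big)\,\dd\|Y\| .
\]
On $Y$ we have, by \eqref{calderon}, Lemma \ref{lem:kernel} and the monotonicity formula,
\[
\delta\partial_\delta P_\delta\log|s|=\delta^2K_\delta^2\big(\|Y\|-\tau/2\pi\big)\ge1-C\delta .
\]
Therefore $P_\delta\log|s|-\log\delta+C\delta$ decreases as $\delta\downarrow0$. By a Taylor expansion of $s$ its limit is $\log|\nabla s|+c_\Psi/\pi$. Monotone convergence and \eqref{WL} give the formula for $\ren(u)$.

The restriction of $\nabla s$ to $Y$ is a holomorphic section. It vanishes identically on a component exactly when that component is multiple. Otherwise $\log|\nabla s|$ is integrable on it, as one sees on a resolution. Finally, let $Y\in\mathcal C$ be reduced. Then $\mathcal O(Y)$ and $E$ are isomorphic as smooth Hermitian bundles. An $m$-th root $u$ of $s/|s|$, constructed as in the proof of Corollary \ref{cor}, has smooth $\lambda_u$. So $GL_0(u)<\infty$.
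\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kahler}(ii)]
By (i), $Y$ is reduced. If $s'$ is another nonzero section of $\mathcal O(Y)$, multiplying $u$ by the phase of $s'/s$ replaces $Y$ by the divisor of $s'$ and does not change $\lambda_u$. Hence $Y$ minimizes $\mathcal K$ in its linear system.

Suppose that the claim on the singular set fails. If $n=4$, let $x_0$ be a singular point. If $n\ge6$, the singular set contains a piece $Z$ of a complex submanifold of complex codimension three in $M$, and we take $x_0\in Z$. By Bertini's theorem there is a section $\sigma$ with $\sigma(x_0)\ne0$ whose divisor is smooth and has no component in common with $Y$. The divisor $Y_t$ of $s_t:=s-t\sigma$ is then smooth for all small $t\in\C\setminus\{0\}$. The measure $\|Y_t\|$ depends continuously on $t$, by the Poincar\'e--Lelong formula.

\emph{Step 1 (Averaging over the pencil):}
Let $g:=s/\sigma$ and $\ell_\rho:=\log^+(\rho/|g|)$. The mean of $\log|s_t|-\log|s|$ over $|t|=\rho$ is $\ell_\rho$.

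On the analytic set $\tilde M:=\{(x,t):s_t(x)=0\}$ the section $\nabla s_t$ is holomorphic. Hence the smooth functions $f_\eta:=\frac12\log(|\nabla s_t|^2+\eta)$ satisfy $\dd\dd^cf_\eta\ge-C\Omega$ on $\tilde M$, with $C$ independent of $\eta>0$. Up to a null set $\tilde M$ is the graph of $g$, so we may regard $f_\eta$ as a function on $M$. Let $I_\eta(t):=\int f_\eta(\cdot,t)\,\dd\|Y_t\|$, which is continuous. For $\zeta\in C^\infty_c(\C)$, the coarea formula and Stokes' theorem on $\tilde M$ give
\[
\int_\C I_\eta\,\DD\zeta=\int_Mf_\eta\,\DD(\zeta\circ g)=\int_M(\zeta\circ g)\,\DD f_\eta .
\]
By Jensen's formula, the mean of $I_\eta(t)-I_\eta(0)$ over $|t|=\rho$ equals $\frac1{2\pi}\int_M\ell_\rho\,\DD f_\eta$. We let $\eta\to0$, using monotone convergence for $I_\eta$ and Fatou's lemma for $\DD f_\eta\ge-C$. Since $\mathcal K(Y_t)\ge\mathcal K(Y)$, we obtain
\begin{equation}\label{stab}
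\int_M\ell_\rho\,(\DD f_0-\tau)\le0\qquad\text{for all small }\rho>0 ,
\end{equation}
where $\DD f_0$ is the pointwise Laplacian.

\emph{Step 2 (A stability inequality):}
On $Y_t$ let $\xi:=1/|\dd g|=|\sigma|/|\nabla s_t|$. From $\dd\dd^cf_0\ge-C\Omega$ we get $\DD f_0\ge\DD_tf_0-C$. By \eqref{stab} and the coarea formula there is a sequence of nonzero $t\to0$ with
\[
\int_{Y_t}\xi^2\,\DD_tf_0\le C\int_{Y_t}\xi^2 .
\]
The function $\xi^2$ is smooth on $Y_t$. Where $\sigma\ne0$,
\[
\tfrac12\DD_t\xi^2=2|\dd\xi|^2+\xi^2\big(\DD_t\log|\sigma|-\DD_tf_0\big),
\]
and $\DD_t\log|\sigma|$ is bounded there. Integrating over $Y_t$ gives $\int_{Y_t}|\dd\xi|^2\le C\int_{Y_t}\xi^2$.

The submanifolds $Y_t$ have area $A_*$ and bounded mean curvature in $\R^N$. The Michael--Simon inequality \cite{MS} therefore yields $\|\xi\|_q\le C\|\xi\|_2$ for some $q>2$. Since $Y$ is reduced, $\limsup_{t\to0}\|Y_t\|(\{\xi>\lambda\})$ tends to zero as $\lambda\to\infty$. We also have
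\[
\|\xi\|_2^2\le\lambda^2A_*+\|Y_t\|(\{\xi>\lambda\})^{1-2/q}\,\|\xi\|_q^2 .
\]
Choosing $\lambda$ large, we conclude that along the sequence
\begin{equation}\label{xi}
\int_{Y_t}\xi^2+|\dd\xi|^2\le C .
\end{equation}

\emph{Step 3 (Conclusion):}
If $n=4$, then \eqref{xi} implies that $|\nabla s|^{-2}$ is integrable on $Y$ near $x_0$. This is impossible, since $|\nabla s|\le C|x-x_0|$ and $\|Y\|(B_r(x_0))\ge cr^2$.

If $n\ge6$, let $d:=\dist(\cdot,Z)$. Near $x_0$ the Hessian of $d^2/2$ is an orthogonal projection of rank six, up to $O(d)$. Its trace on a plane of codimension two is thus at least $4-O(d)$. So $X:=d\nabla d/(d^2+\eta)$ satisfies
\[
\diver_{Y_t}X\ge(d^2+\eta)^{-1}\ge|X|^2
\]
in a fixed neighborhood of $x_0$. Let $\zeta$ be a cut-off in this neighborhood, equal to $1$ near $x_0$. We test the minimality of $Y_t$ with $\zeta^2\xi^2X$ and obtain the Hardy inequality
\[
\int_{Y_t}\frac{\zeta^2\xi^2}{d^2+\eta}\le4\int_{Y_t}|\dd(\zeta\xi)|^2\le C .
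\]
Let $t\to0$ and then $\eta\to0$. Since $|\nabla s|\le Cd$, it follows that $d^{-4}$ is integrable on $Y$ near $x_0$. On the other hand, by the lower density bound, the part of $\{d<r\}$ in a given neighborhood of $x_0$ has $\|Y\|$-measure at least $cr^{-(n-6)}r^{n-2}=cr^4$ for small $r$. This is a contradiction.
\end{proof}

\appendix
\section{Proof of the one-scale estimate}\label{app}

We prove Proposition \ref{prop:one}. We write $\mu:=\|S\|$ and $\Theta:=\Theta_r$, and use two elementary facts that hold for any finite measure $\mu$. First, $|\nabla\Theta|\le\Theta/r$. Second, the measure $(1+\Theta)^{-1}\mu$ gives mass at most $e^2r^k$ to every ball $B$ of radius $r$, because $\Theta\ge e^{-2}r^{-k}\mu(B)$ on $B$.

\begin{proof}[Proof of Proposition \ref{prop:one}]
\emph{Step 1 (Proof of (i)):}
Let $s:=|x-y|/r$ and $\nu:=(x-y)/|x-y|$. The field $\xi(x):=e^{-s}(x-y)$ has $\diver_S\xi=(k-s)e^{-s}+se^{-s}|\Pi_x^\perp\nu|^2$. By \eqref{firstvar} and Young's inequality,
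\[
r\partial_r\Theta(y)=r^{-k}\int(s-k)e^{-s}\,\dd\mu(x)\ge r^{-k}\int se^{-s}\big(\tfrac12|\Pi_x^\perp\nu|^2-C\eta_r\big)\,\dd\mu(x).
\]
We integrate against $(1+\Theta(y))^{-2}\dd\mu(y)$ and use the second fact above:
\begin{equation}\label{mono}
r\partial_rG_r(S)\ge\tfrac12\mathcal E-C\eta_r\MM(S),\qquad\mathcal E:=r^{-k}\iint\frac{se^{-s}|\Pi_x^\perp\nu|^2}{(1+\Theta(y))^2}\,\dd\mu(x)\,\dd\mu(y).
\end{equation}
The density of $\mu$ is at least one almost everywhere, so $\liminf_{r\to0}G_r(S)\ge g_*\MM(S)$. Integrating \eqref{mono} proves (i).

\emph{Step 2 (Proof of (ii)):}
Let $\mu':=\|S'\|$ and let $\zeta\ge0$ be Lipschitz. Compare $S$ with $S-\partial(R\llcorner\{\zeta>t\})$. For almost every $t>0$ this gives
\[
\mu(\{\zeta>t\})\le\mu'(\{\zeta>t\})+\MM(\langle R,\zeta,t\rangle)+\MM(R)/\rho .
\]
Integrating in $t$ and exchanging $S$ and $S'$, we get
\begin{equation}\label{cut}
\Big|\int\zeta\,\dd(\mu-\mu')\Big|\le\big(\operatorname{Lip}\zeta+\rho^{-1}\sup\zeta\big)\MM(R).
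\end{equation}
The derivative of $G_r$ along $\mu_t:=t\mu+(1-t)\mu'$ is $\int\zeta_t\,\dd(\mu-\mu')$, where
\[
\zeta_t(x):=\frac{\Theta(x)}{1+\Theta(x)}+r^{-k}\int\frac{e^{-|x-y|/r}}{(1+\Theta(y))^2}\,\dd\mu_t(y)
\]
and $\Theta$ refers to $\mu_t$. By the two facts above, $\sup\zeta_t+r\operatorname{Lip}\zeta_t\le C$. So (ii) follows from \eqref{cut}.

It remains to prove (iii). By (i), we may assume that $\eta_r$ is small.

\emph{Step 3 (Large density):}
We claim that there are constants $C_2$, $C_3$ such that
\begin{equation}\label{large}
\mu(\{\Theta>C_2t\})\le C_3\,r^{-2}\int_M(f-t)_+\qquad\text{for all }t>0 .
\end{equation}
Let $\bar r:=Ar$, with a large constant $A$ to be fixed. Since $\eta_r$ is small, we may assume that $\bar r$ is small and $\bar r\le\rho$. We work in normal coordinates at a point $z$, with coordinate balls $U_s$. Let $\varphi_r:=r^{-n}\varphi(\cdot/r)$. By Lemma \ref{lem:kernel}, $K_rS$ differs from the Euclidean convolution $\varphi_r*S$ by at most $C\bar r\mu(U_{3\bar r})$ in $L^1(U_{2\bar r})$. In $U_{2\bar r}$, the cycle $S-\chi(0)^{-1}\varphi_r*S$ bounds a current of mass at most $Cr\mu(U_{3\bar r})$. By the Poincar\'e lemma in $L^1$ (see \cite{IL}), $\varphi_r*S$ bounds there a current of mass at most $C\bar r\|\varphi_r*S\|_{L^1(U_{2\bar r})}$. Hence $S=\partial R$ in $U_{2\bar r}$ for a real current $R$ with
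\[
\MM(R)/\bar r\le C\int_{U_{2\bar r}}|K_rS|+C(A^{-1}+\bar r)\,\mu(U_{3\bar r}).
\]

Since $R$ has codimension one, it can be chosen integral \cite{Fed}. Indeed, if $R_0$ is any integral filling, then $R=R_0+\partial h$ for a $BV$ function $h$, regarded as an $n$-current. By the coarea formula, the mean over $t\in(0,1)$ of the mass of $R_0+\partial\lfloor h+t\rfloor$ is $\MM(R)$.

We compare $S$ with $S-\partial(R\llcorner U_s)$ for a good slice $s\in(\bar r,2\bar r)$ and obtain
\[
\mu(U_{\bar r})\le C\int_{U_{2\bar r}}|K_rS|+C(A^{-1}+\bar r)\,\mu(U_{3\bar r}),
\]
with $C$ independent of $A$. Multiply by $w_y(z):=e^{-|z-y|/\bar r}$ and integrate over $z\in M$. We fix $A$ so large that the last term can be absorbed. Then
\[
\Theta(y)\le r^{-k}\int w_y\,\dd\mu\le Cr^{-n}\int_Mw_yf\le C't+Cr^{-n}\int_Mw_y(f-t)_+ .
\]
Consequently $\int_{\{\Theta>2C't\}}\Theta\,\dd y\le C\int_M(f-t)_+$. If $\Theta(x)>2eC't$, then $\Theta>2C't$ on $B_r(x)$. Since $\mu(B_r(y))\le er^k\Theta(y)$, Fubini's theorem gives \eqref{large}.

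\emph{Step 4 (Bounded density):}
Let $\lambda:=2\max\bar\varphi$, and let $\sigma$ be the truncation of $r^2K_rS$ at length $\lambda$. Put $q:=\langle K_r\sigma,\vec S\rangle$. Then
\begin{equation}\label{q}
\int q\,\dd\mu=r^{-2}\int_Mf\min\{f,\lambda\},\qquad|1-q|\le C_4 .
\end{equation}
Fix $\Lambda_1>0$. Let $z\in\spt S$ with $\Theta(z)\le\Lambda_1$, and let $V$ be a Borel set with $B_{r/2}(z)\cap\spt S\subset V\subset B_r(z)$. We claim that
\begin{equation}\label{local}
\int_V(1-q)\,\dd\mu\le C(\Lambda_1)\Big(r^{-k-2}\iint_{B_{8r}(z)\times B_{8r}(z)}|\Pi_x^\perp(x-y)|^2\,\dd\mu\,\dd\mu+\eta_rr^k\Big).
\end{equation}

Suppose that \eqref{local} fails along a sequence with constants tending to infinity. Translate $z$ to the origin and dilate by $1/r$. The masses are locally bounded, and so is the left-hand side. Hence the double integral and $\eta_r$ tend to zero. A subsequence of the cycles converges to an integral cycle $S_\infty$ in $\R^n$, with $0\in\spt S_\infty$. Almost minimality implies the convergence of the mass measures, by the comparison used in Step 2 (cf.\ \cite[\S34]{Sim}). By Reshetnyak's theorem the cycles converge as oriented varifolds. In the limit, $\Pi_x^\perp(x-y)=0$ for almost all pairs $x,y\in B_8$. By the constancy theorem, $S_\infty$ coincides in $B_8$ with a plane $\Pi$ of integer multiplicity $\theta\ge1$. The functions $f$ converge uniformly on $B_3$ to $\theta\bar\varphi(\Pi^\perp x)$.

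If $\theta\ge2$, then $q$ converges in measure on $B_1$ to $\int\bar\varphi\min\{\theta\bar\varphi,\lambda\}\ge2$. Since $\mu(V)\ge c$, the left-hand side of \eqref{local} is eventually negative. This is a contradiction.

If $\theta=1$, then eventually $f<\lambda$ on $B_3$, so the truncation is inactive there. By Allard's theorem, $S$ is in $B_6$ a $C^1$ graph over $\Pi$ with small slope and multiplicity one. Let $x\in V\cap\spt S$. By Lemma \ref{lem:kernel},
\[
q(x)=\int\Phi(|x-y|)\,\langle\vec S(x),\vec S(y)\rangle\,\dd\mu(y)+O(\eta_r).
\]
The support of $S$ is also a graph over its tangent plane at $x$, and the Jacobian of the projection is $\langle\vec S(x),\vec S(y)\rangle$. Therefore
\[
\int_{B_6}\Phi(|\Pi_x(x-y)|)\,\langle\vec S(x),\vec S(y)\rangle\,\dd\mu(y)=\int_{\R^k}\Phi=1 .
\]
Since $\Phi$ is smooth and radial, $|\Phi(|x-y|)-\Phi(|\Pi_x(x-y)|)|\le C|\Pi_x^\perp(x-y)|^2$. So \eqref{local} holds with a fixed constant, which is again a contradiction.

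\emph{Step 5 (Proof of (iii)):}
Set $\Lambda:=\lambda+C_3C_4$ and $\Lambda_1:=eC_2\Lambda$. Take a maximal $r$-separated set of points $z\in\spt S$, and partition $\spt S$ into the corresponding Voronoi cells $V$. There are at most $Cr^{-k}\MM(S)$ cells, and the balls $B_{8r}(z)$ have bounded overlap.

If $\Theta(z)\le\Lambda_1$ we use \eqref{local}. In this case $\Theta\le e^8\Lambda_1$ on $B_{8r}(z)$, so the double integrals add up to at most $C\mathcal E$. The other cells lie in $\{\Theta>C_2\Lambda\}$, and for them we use \eqref{large}. With \eqref{q} we obtain
\[
\MM(S)\le r^{-2}\int_M\Big(f\min\{f,\lambda\}+C_3C_4(f-\Lambda)_+\Big)+C\mathcal E+C\eta_r\MM(S).
\]
The integrand is at most $f\min\{f,\Lambda\}$, and $\mathcal E$ is bounded by means of \eqref{mono}. This proves (iii).
\end{proof}

\end{document}
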